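\documentclass{amsart}
\usepackage[noadjust]{cite}
\usepackage{geometry,amsmath,amssymb,dsfont}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\mc}{\mathcal}
\newcommand{\A}{{\mc A}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\dd}{{\,\mathrm d}}
\newcommand{\ee}{{\mathrm e}}
\newcommand{\sub}{\varrho}
\newcommand{\bbo}{\mathds{1}}
\newcommand{\exend}{\hfill$\Diamond$}
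\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title{Bijective Substitutions Have Singular Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture that every bijective substitution on a finite alphabet has purely singular spectrum. The result holds in every dimension, and on compact alphabets whenever the columns lie in a compact group, which need not be abelian. Each irreducible representation of this group gives either a periodic weight or singular continuous diffraction. We also show that a primitive constant-length substitution on a finite alphabet has a Lebesgue component if and only if some non-zero weight has finitely supported autocorrelation. It follows that a bijective first or last column already forces singularity, and that a Lebesgue component is never simple. Finally, an example on a Cantor alphabet shows that compactness of the group cannot be dropped.
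\end{abstract}

\maketitle

\section{Introduction}

A constant-length substitution is bijective when each of its columns permutes the alphabet. It has been conjectured that such a substitution on a finite alphabet never has an absolutely continuous spectral component; see \cite[Sec.~1]{MRW}. This is known when the columns commute \cite{Queffelec,BG-squiral,Bartlett,BGM}, in which case the spectrum is described by scalar Riesz products. Ma\~nibo, Rust and Walton \cite{MRW} extended the abelian theory to compact alphabets. They proved that each character of the group of columns gives a Dirac comb which is either periodic or has singular continuous diffraction.

For non-commuting columns the Riesz products are matrix-valued, and to our knowledge only individual examples and sufficient criteria have been available. Bartlett's algorithm \cite{Bartlett} settles the table tiling and an example of Queff\'elec. Berlinkov and Solomyak \cite{BS} proved that a Lebesgue component in length $L$ requires an eigenvalue of modulus $\sqrt L$ for the substitution matrix. Singularity also follows whenever a certain Lyapunov exponent can be shown to be small enough \cite{BGM,BuSo}.

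In this work, we prove the conjecture (Theorem~\ref{thm:singular}). We allow any dimension, any compact alphabet and any compact group of columns, and we assume neither primitivity nor aperiodicity. The first step is classical: the trace of an absolutely continuous matrix Riesz product has constant density \cite{Queffelec,Bartlett}. We read this fact as a system of linear equations over the field of rational functions. Its solution space is preserved by renormalisation, and a comparison of leading coefficients shows that every solution has trace zero, which is a contradiction. We then extend the dichotomy of \cite{MRW} from characters to all irreducible representations (Theorem~\ref{thm:dichotomy}), and show that the resulting measures are carried by sets of less than full dimension (Corollary~\ref{coro:dim}).

We next drop bijectivity. The standard substitutions with a Lebesgue component are that of Rudin and Shapiro and its relatives built from Hadamard matrices \cite{Queffelec,Frank,CGS}. Theorem~\ref{thm:lebesgue} shows that two of their special features are unavoidable. A primitive constant-length substitution on a finite alphabet has a Lebesgue component exactly when some non-zero weight has finitely supported autocorrelation. In dimension one, this happens exactly when some non-zero weight satisfies the square-root bound of Rudin and Shapiro. As a consequence, the spectrum is singular as soon as the first \emph{or} the last column is bijective. Moreover, a Lebesgue component has multiplicity at least two, and the criterion of \cite{BS} holds in all dimensions, with two eigenvalues in place of one (Corollary~\ref{coro:corner}).

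On an infinite alphabet, one may ask whether bijectivity alone implies singularity. It does not: Theorem~\ref{thm:example} gives a primitive, strictly ergodic, bijective substitution of length two on a Cantor set with Lebesgue diffraction.

\section{Substitutions on compact alphabets}

\subsection{General theory}
We combine the compact alphabets of \cite{MRW,MRW:compact} with the constant shapes of \cite{Cabezas}. Let $Q\in\Mat(d,\Z)$ have all its eigenvalues outside the closed unit disc, put $q=|\det Q|$, and let $D\ni0$ be a set of representatives of $\Z^d/Q\Z^d$. Then $D_N=D+QD+\dots+Q^{N-1}D$ represents $\Z^d/Q^N\Z^d$. We assume the usual F{\o}lner condition
\begin{equation}\label{eq:folner}
\varepsilon_N(m):=q^{-N}\,\#\{k\in D_N\mid k+m\notin D_N\}\xrightarrow{\,N\to\infty\,}0\qquad(m\in\Z^d).
\end{equation}
It holds for \emph{constant length} $L$, where $d=1$, $Q=L$ and $D=\{0,\dots,L-1\}$. It also holds for \emph{block} substitutions, whose shapes are products of these.

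\begin{definition}
A \emph{substitution} $\sub$ on a compact Hausdorff space $\A$ is a family of continuous maps $\sub_j\colon\A\to\A$, $j\in D$, called \emph{columns}. It acts on $\A^{\Z^d}$ by $\sub(w)_{j+Qm}=\sub_j(w_m)$.
\end{definition}

The column of $\sub^N$ at $k=j_0+Qj_1+\dots+Q^{N-1}j_{N-1}\in D_N$ is $\sub^{(N)}_k=\sub_{j_0}\circ\dots\circ\sub_{j_{N-1}}$. The patterns $(\sub_k^{(N)}(a))_{k\in D_N}$ are the \emph{supertiles}. The subshift $X$ consists of those $w\in\A^{\Z^d}$ whose finite subpatterns are, up to translation, limits of subpatterns of supertiles. With $(\sigma^mw)_k=w_{k+m}$, compactness gives $X=\bigcup_{k\in D_N}\sigma^k\sub^N(X)$ for every $N$. An \emph{invariant measure} is a shift-invariant Radon probability measure on $X$.

We call $\sub$ \emph{primitive} if each non-empty open subset of $\A$ contains a letter of every supertile of some level. On a finite alphabet, this implies that $X$ is minimal and uniquely ergodic \cite{Queffelec,Cabezas}.

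Let $\Z^d$ act on the tower $X_N=D_N\times X$ by $m\cdot(k,w)=(k',\sigma^{m'}w)$, where
\begin{equation}\label{eq:carry}
k+m=k'+Q^Nm',\qquad k'\in D_N .
\end{equation}
The map $p_N(k,w)=\sigma^k\sub^N(w)$ is a continuous equivariant surjection onto $X$. As $\Z^d$ is amenable, every invariant measure $\mu$ lifts to an invariant measure on $X_N$. The lift is the product of the uniform measure on $D_N$ and an invariant measure $\mu_N$, so
\begin{equation}\label{eq:desub}
\mu=q^{-N}\sum_{k\in D_N}(\sigma^k\sub^N)_*\,\mu_N .
\end{equation}

\subsection{Compactly bijective substitutions}
Following \cite{MRW}, we call $\sub$ \emph{bijective} if its columns are homeomorphisms. It is \emph{compactly bijective} if the closed group $\mc G$ that they generate is, in addition, compact in the compact-open topology. The two notions agree on finite alphabets.

Let $\pi\colon\mc G\to\mathrm U(n)$ be an irreducible representation. A \emph{$\pi$-weight} is a continuous map $F\colon\A\to\C^n$ with $F(ga)=\pi(g)F(a)$ for all $g\in\mc G$ and $a\in\A$. By the Peter--Weyl theorem, the components of all $\pi$-weights, as $\pi$ varies, span a dense subspace of $C(\A)$.

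\section{Spectral theory}

\subsection{Diffraction and dynamical spectrum}
For $x\in\T^d=\R^d/\Z^d$, we write $z^m=\ee^{2\pi\ii m\cdot x}$, and for a matrix of measures $M$ we put $\widehat M(m)=\int z^{-m}\dd M$. We call $M$ \emph{positive} if its values are positive semidefinite. The transfer operator of the endomorphism $Tx=Q^{\mathsf T}x$ is $\mc Lf(x)=q^{-1}\sum_{Ty=x}f(y)$. We write $\tau f=f\circ T$, so that $\tau z^m=z^{Qm}$, and extend $\tau$ to measures by $\int f\dd(\tau M)=\int\mc Lf\dd M$. This operation is weak-$*$ continuous and preserves both absolute continuity and singularity.

Fix an invariant measure $\mu$. A continuous $F\colon\A\to\C^n$ has a positive \emph{correlation measure} $\Sigma_F$, whose Fourier coefficients are the autocorrelation coefficients
\[
\widehat{\Sigma}_F(m)=\int_XF(w_m)F(w_0)^*\dd\mu(w).
\]
For a scalar weight $u$, $\Sigma_u$ is the spectral measure of $w\mapsto u(w_0)$. If $X$ is uniquely ergodic, its periodic extension is the diffraction of every comb $\sum_mu(w_m)\delta_m$ with $w\in X$. We say that $(X,\mu)$ has \emph{singular spectrum} if all $f\in L^2(X,\mu)$ have singular spectral measures. The next reduction is standard for finite alphabets \cite{Queffelec,Bartlett}.

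\begin{lem}\label{lem:reduction}
Suppose that $\Sigma_u$ is singular for every $u\in C(\A)$ and every invariant measure. Then $(X,\mu)$ has singular spectrum for every invariant measure $\mu$.
\end{lem}

\begin{proof}
Consider the function on $X_N$ that equals $u(w_0)$ on one level $\{k\}\times X$ and vanishes elsewhere. Its spectral measure is $q^{-N}\tau^N\Sigma_u$, with $\Sigma_u$ computed for $\mu_N$, and this is singular.

Now let $f$ be a continuous function of the letters in a finite set $\Omega\subset\Z^d$. If $k+\Omega\subset D_N$, then $f\circ p_N(k,w)$ is a continuous function of $w_0$ alone. So the squared distance from $f\circ p_N$ to the singular subspace of $L^2(X_N)$ is at most $\|f\|_\infty^2\sum_{m\in\Omega}\varepsilon_N(m)$. This squared distance is the absolutely continuous mass of the spectral measure of $f$, which therefore vanishes. Such $f$ are dense in $L^2(X,\mu)$.
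\end{proof}

\subsection{Matrix Riesz products}\label{sec:riesz}
Let $A_j\in\Mat(n,\C)$, $j\in D$, be such that the products $A^{(N)}_k=A_{j_0}\cdots A_{j_{N-1}}$ are uniformly bounded. We drop the superscript when $N$ is clear. The family is \emph{normalised} if $\sum_jA_j^*A_j=q\bbo$. Put
\[
P=q^{-1/2}\sum_{j\in D}A_jz^j,\qquad P_N=P\,\tau(P)\cdots\tau^{N-1}(P)=q^{-N/2}\sum_{k\in D_N}A_k^{(N)}z^k .
\]
Up to normalisation, this is the cocycle of \cite{BGM,BuSo}. For matrix-valued functions and measures, let $\Theta M=P\,\tau(M)P^*$. We call a measure $M$ \emph{fixed} if it is positive and $\Theta M=M$. With $k'$ and $m'$ as in Eq.~\eqref{eq:carry}, one has
\begin{equation}\label{eq:fourier}
\widehat{\Theta^NM}(m)=q^{-N}\sum_{k\in D_N}A_{k'}\,\widehat M(m')\,A_k^* .
\end{equation}
We also put $\Phi(Y)=q^{-1}\sum_jA_jYA_j^*$. The following facts go back to \cite{Queffelec}; see also \cite{Bartlett}.

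\begin{lem}\label{lem:riesz}
\leavevmode
\begin{enumerate}
\item If $F\circ\sub_j=A_jF$ for all $j$, then $\Sigma_F=\Theta^N\Sigma_F^{(N)}$, where $\Sigma^{(N)}_F$ is computed for $\mu_N$.
\item For positive $M$, the Fourier coefficients at $m$ of $\Theta^NM$ and of $P_N\widehat M(0)P_N^*\dd x$ differ by $O\big(\varepsilon_N(m)\|\widehat M(0)\|\big)$.
\item A fixed measure $M$ is determined by $\widehat M(0)$, which is fixed by $\Phi$. The absolutely continuous part of $M$ is again fixed.
\item If the family is normalised and $M$ is fixed, then $\tr M$ is $T$-invariant. If also $M=W\dd x$, then $\tr W$ is almost everywhere constant.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), compare Eqs.~\eqref{eq:desub} and \eqref{eq:fourier}. For (ii), note that only a proportion $\varepsilon_N(m)$ of the terms in Eq.~\eqref{eq:fourier} have $m'\ne0$. Part (iii) follows from (ii), from Eq.~\eqref{eq:fourier} with $m=0$, and from the fact that $\Theta$ respects the Lebesgue decomposition. In (iv), Eq.~\eqref{eq:fourier} gives $\tr\widehat M(Qm)=\tr\Phi(\widehat M(m))=\tr\widehat M(m)$. This is $T$-invariance, and the last claim follows by the Riemann--Lebesgue lemma.
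\end{proof}

Sorting monomials by their residues modulo $Q^N\Z^d$, we can write
\begin{equation}\label{eq:C}
P_N^*P_N-\bbo=\sum_{k\in D_N}z^k\,\tau^N(C_{N,k})
\end{equation}
with matrices $C_{N,k}$ of Laurent polynomials. The characters $z^k$, $k\in D_N$, are linearly independent on each fibre of $T^N$. So, for $x\in\T^d$ and $Y\in\Mat(n,\C)$, the condition
\begin{equation}\label{eq:flat}
\tr\big(P_N(y)YP_N(y)^*\big)=\tr Y\qquad\text{for all }N\geqslant1\text{ and }y\in T^{-N}x
\end{equation}
is equivalent to $\tr(C_{N,k}(x)Y)=0$ for all $N$ and $k$. If the family is normalised and $W\dd x$ is fixed, then $W=\Theta^NW$ has constant trace. Hence $Y=W(x)$ satisfies Eq.~\eqref{eq:flat} for almost every $x$.

\section{Singular and Lebesgue spectrum}

\subsection{Compactly bijective substitutions}
Let $\K=\C(z_1,\dots,z_d)$. The maps $\tau$ and $\Theta$, and the adjoint on $\T^d$, all act on $\Mat(n,\K)$.

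Let $\xi\in\R^d$ have rationally independent coordinates. For a non-zero Laurent polynomial $f=\sum f_mz^m$, let $v_\xi(f)$ be the least value of $\xi\cdot m$ with $f_m\ne0$, and let $\lc_\xi(f)$ be the corresponding coefficient. Both extend to $\K$, where $v_\xi$ is a valuation. For a non-zero matrix $Y$ over $\K$, let $v_\xi(Y)$ be the least valuation of an entry. Let $\lc_\xi(Y)$ be the complex matrix formed by the leading coefficients of the entries that attain it, with zeros elsewhere. In a product of matrices, valuations add and leading coefficients multiply, provided that the product of the leading coefficients is non-zero.

\begin{prop}\label{prop:key}
If all $A_j$ are unitary, then every fixed measure is singular.
\end{prop}

\begin{proof}
Otherwise, Lemma~\ref{lem:riesz} gives a fixed measure $W\dd x$ with $\tr W=1$. Let
\[
\mc S=\big\{Y\in\Mat(n,\K)\ \big|\ \tr\Theta^NY=\tau^N(\tr Y)\text{ for all }N\geqslant1\big\}.
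\]
Since $\Theta(fY)=\tau(f)\,\Theta Y$ for $f\in\K$, this is a $\K$-subspace, say of dimension $s$. It satisfies $\Theta\mc S\subseteq\mc S$, because $\tr\Theta^{N+1}Y=\tau^{N+1}(\tr Y)=\tau^N(\tr\Theta Y)$ for $Y\in\mc S$.

We claim that some $Y_0\in\mc S$ has non-zero trace. By Eq.~\eqref{eq:C}, $\mc S$ contains the common kernel of the $\K$-linear forms $Y\mapsto\tr(C_{N,k}Y)$. If the trace vanished on this kernel, then $\bbo$ would be a finite $\K$-linear combination of the $C_{N,k}$. But $\tr(C_{N,k}W)=0$ almost everywhere, so we would get $\tr W=0$. This proves the claim.

Fix $\xi$ as above and $N\geqslant1$. The vector $\xi'=(Q^{\mathsf T})^N\xi$ also has rationally independent coordinates, and $v_\xi\circ\tau^N=v_{\xi'}$ and $\lc_\xi\circ\,\tau^N=\lc_{\xi'}$. There is a basis $Y_1,\dots,Y_s$ of $\mc S$ such that $v_{\xi'}(Y_i)=0$ and the $\lc_{\xi'}(Y_i)$ are linearly independent over $\C$. To find it, write any basis as an $n^2\times s$ matrix, choose an $s\times s$ submatrix whose determinant has least valuation, and multiply on the right by its inverse. By Cramer's rule, all entries then have non-negative valuation, and $s$ of the rows form the identity matrix.

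Let $k_-$ and $k_+$ minimise and maximise $\xi\cdot k$ on $D_N$, and put $b_N=\xi\cdot(k_+-k_-)$. Since $A_{k_-}$ and $A_{k_+}$ are invertible, the elements $Y_i'=\Theta^NY_i=P_N\tau^N(Y_i)P_N^*$ of $\mc S$ satisfy
\[
v_\xi(Y'_i)=-b_N,\qquad\lc_\xi(Y'_i)=q^{-N}A_{k_-}\lc_{\xi'}(Y_i)A_{k_+}^*,\qquad v_\xi(\tr Y_i')=v_{\xi'}(\tr Y_i)\geqslant0 .
\]
These leading coefficients are again linearly independent. So, for $f_1,\dots,f_s\in\K$ not all zero and $t=\min_iv_\xi(f_i)$, we have
\[
v_\xi\Big(\sum_if_iY_i'\Big)=t-b_N,\qquad v_\xi\Big(\tr\sum_if_iY_i'\Big)\geqslant t .
\]
The first relation shows that the $Y'_i$ are independent over $\K$, and hence form a basis of $\mc S$. Expanding $Y_0$ in this basis gives
\[
v_\xi(\tr Y_0)-v_\xi(Y_0)\geqslant b_N .
\]
The left side is finite and does not depend on $N$. By Eq.~\eqref{eq:folner}, each $m\in\Z^d$ lies in $D_N-D_N$ for large $N$, so $b_N\to\infty$. This is a contradiction.
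\end{proof}

\begin{theorem}\label{thm:singular}
If $\sub$ is compactly bijective, then $(X,\mu)$ has singular spectrum for every invariant measure $\mu$. In particular, this holds for every bijective substitution on a finite alphabet.
\end{theorem}

\begin{proof}
Let $\pi$ be an irreducible representation of $\mc G$ and put $A_j=\pi(\sub_j)$. All the measures $\Theta^N(\bbo\dd x)$ have total mass $\bbo$. By Lemma~\ref{lem:riesz}(ii), their Fourier coefficients form Cauchy sequences, so the weak-$*$ limit
\[
\Sigma_\pi=\lim_{N\to\infty}P_NP_N^*\dd x
\]
exists. It is fixed, and hence singular by Proposition~\ref{prop:key}.

Let $F$ be a $\pi$-weight. By Lemma~\ref{lem:riesz}(i) and (ii), $\Sigma_F$ is the weak-$*$ limit of $P_NM_NP_N^*\dd x$, where $M_N=\int F(w_0)F(w_0)^*\dd\mu_N\leqslant\|F\|_\infty^2\bbo$. Therefore
\begin{equation}\label{eq:dominate}
\Sigma_F\leqslant\|F\|^2_\infty\,\Sigma_\pi .
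\end{equation}
By the Peter--Weyl theorem, $\Sigma_u$ is singular for all $u\in C(\A)$ and all invariant measures. Now apply Lemma~\ref{lem:reduction}.
\end{proof}

We keep the notation of this proof. If $\Phi(Y)=Y$, then $Y$ commutes with every $A_j$, by strict convexity of the Hilbert--Schmidt norm. It is then scalar by Schur's lemma. So Lemma~\ref{lem:riesz}(iii) shows that \emph{every fixed measure is a multiple of $\Sigma_\pi$}. The next theorem extends the dichotomy in \cite[Sec.~4.1]{MRW}, which concerns $n=d=1$.

\begin{theorem}\label{thm:dichotomy}
Let $\sub$ be compactly bijective, let $\pi$ be an irreducible representation of $\mc G$, and let $F$ be a $\pi$-weight with $\Sigma_F\ne0$. The following are equivalent:
\begin{enumerate}
\item $\Sigma_F$ is not purely singular continuous;
\item $\widehat\Sigma_\pi(e_i)$ is unitary for each standard basis vector $e_i$ of $\Z^d$;
\item there is a homomorphism $\Lambda\colon\Z^d\to\mathrm U(n)$ such that $A_i=\Lambda(i-j)A_j$ and $A_j\Lambda(m)=\Lambda(Qm)A_j$ for all $i,j\in D$ and $m\in\Z^d$;
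\item the sequences $(F(w_m))_m$, $w\in X$, are all periodic under one finite-index subgroup of $\Z^d$;
\item $\Sigma_F$ is pure point.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications (iv)$\Rightarrow$(v)$\Rightarrow$(i) are immediate.

(i)$\Rightarrow$(iii). By Eq.~\eqref{eq:dominate}, the singular measure $\Sigma_\pi$ has an atom. As $\tr\Sigma_\pi$ is $T$-invariant, the atom lies on a periodic orbit $O$, the points of $O$ have equal mass, and $T^{-1}O\setminus O$ is null. The restriction of $\Sigma_\pi$ to $O$ is thus fixed, and so equals $\Sigma_\pi$. Hence the spaces $E_x=\ran\Sigma_\pi(\{x\})$, $x\in O$, span $\C^n$. For $x\in O$, we have
\[
\Sigma_\pi(\{x\})=G_x\,\Sigma_\pi(\{Tx\})\,G_x^*,\qquad G_x=q^{-1}\sum_{j\in D}\ee^{2\pi\ii j\cdot x}A_j .
\]
Taking traces shows that the contraction $G_x$ is isometric on $E_{Tx}$. By strict convexity, the unitaries $\ee^{2\pi\ii j\cdot x}A_j$ coincide on $E_{Tx}$, and they map it onto $E_x$.

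By iteration, $A^{(N)}_{k+m}(A_k^{(N)})^*$ acts on each $E_x$ as the scalar $\ee^{-2\pi\ii m\cdot x}$ whenever $k,k+m\in D_N$. Such $k$ and $N$ exist for every $m$, by Eq.~\eqref{eq:folner}. Since the $E_x$ span $\C^n$, this unitary depends only on $m$, and it defines a homomorphism $\Lambda$. The first relation in (iii) is the case $N=1$. The second holds on each $E_{Tx}$, because $A_jE_{Tx}=E_x$ and $m\cdot Tx=Qm\cdot x$.

(iii)$\Rightarrow$(ii) and (iv). Induction on $N$ gives $A_{k}=\Lambda(k-k')A_{k'}$ for all $k,k'\in D_N$. Hence $\widehat\Sigma_\pi(m)=\Lambda(m)$, and $F(w_m)=\Lambda(m)F(w_0)$ on $X$. As $\Lambda\circ Q$ is conjugate to $\Lambda$, the map $T$ permutes the finitely many characters that occur in $\Lambda$. Periodic points of $T$ have finite order, so $\Lambda$ has finite image.

(ii)$\Rightarrow$(v). Let $v$ be a unit eigenvector of $\widehat\Sigma_\pi(e_i)$. The probability measure $v^*\Sigma_\pi v$ has a Fourier coefficient of modulus one at $e_i$, so $z_i$ is constant on its support. Summing over an orthonormal eigenbasis, we see that $z_i$ takes finitely many values on the support of $\Sigma_\pi$. So this support is finite, and Eq.~\eqref{eq:dominate} applies.
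\end{proof}

\begin{example}
In constant length $L$, condition (iii) says that $A_j=U^jA_0$ for a unitary $U$ with $A_0UA_0^{-1}=U^L$. For $n=1$ this forces $U^{L-1}=1$, as in \cite{MRW}. It can also hold with $n=2$: take $L=2$ and the two-dimensional irreducible representation of $S_3$, with $A_0$ of order two and $U$ of order three.

If $\mc G$ is connected, then (iii) forces $n=1$. Indeed, $\pi(\mc G)$ normalises the finite group $\Lambda(\Z^d)$, and hence centralises it. So $\Lambda$ is scalar and the $A_j$ are proportional. For instance, let $\sub\colon a\mapsto(R_0a)(R_1a)$ on the sphere $S^2$, where $R_0$ and $R_1$ generate a dense subgroup of $\mathrm{SO}(3)$. Then $\Sigma_u$ is purely singular continuous for every spherical harmonic $u$ of positive degree. \exend
\end{example}

\begin{coro}\label{coro:dim}
Each $\Sigma_\pi$ is carried by a set of Hausdorff dimension less than $d$.
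\end{coro}

\begin{proof}
The restriction of $\Sigma_\pi$ to a $T$-invariant set is fixed, so $\nu=n^{-1}\tr\Sigma_\pi$ is ergodic. Haar measure is the unique measure of maximal entropy $\log q$ for the expanding map $T$ \cite[Ch.~12]{VO}. So the entropy of $\nu$ is less than some $h<\log q$.

Fix a small $\epsilon>0$. By the Brin--Katok theorem \cite{BK}, the $(N,\epsilon)$-Bowen ball around $\nu$-almost every point has measure at least $\ee^{-Nh}$ for all large $N$. Thus $\nu$ is carried by countably many sets, each of which is covered by at most $\ee^{Nh}$ Bowen balls of radius $2\epsilon$ for all large $N$. Each Bowen ball lies in a translate of the image of a fixed Euclidean ball under $(Q^{\mathsf T})^{-N}$. It is therefore covered by $O(q^{-N}r^{-d})$ balls of radius $r=\|Q\|^{-N}$. This bounds the dimension by $d-(\log q-h)/\log\|Q\|$.
\end{proof}

\subsection{Lebesgue components on finite alphabets}
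We now allow non-invertible columns. The main step is to show that, for a normalised family, an absolutely continuous fixed measure can be chosen with polynomial density. We first need an algebraic lemma.

\begin{lem}\label{lem:divisor}
Let $g\ne0$ be a non-unit of $\C[z_1^{\pm1},\dots,z_d^{\pm1}]$ that divides $\tau(g)$. Then $g$ has a factor $z^\gamma-a$ with $\gamma\in\Z^d$ primitive and $|a|=1$.
\end{lem}

\begin{proof}
Each irreducible factor of $g$ divides $\tau(p')$ for some irreducible factor $p'$ of $g$. Following this relation until it cycles, and replacing $Q$ by a power, we find an irreducible factor $p$ with $p\mid\tau(p)$. Let $Z\subset(\C^\times)^d$ be its zero set, let $\mc N$ be its Newton polytope, and let $\Gamma$ be the group generated by the differences of its exponents.

The map $T$ extends to a finite covering homomorphism of $(\C^\times)^d$, and $TZ\subseteq Z$. As $Z$ is irreducible, $TZ=Z$. So $T^{-N}Z$ is the union of the translates $\zeta Z$ with $\zeta\in\ker T^N$. We have $\zeta Z=Z$ if and only if $\zeta^\gamma=1$ for all $\gamma\in\Gamma$. The number $c_N$ of distinct translates is thus the order of the image of $\Gamma$ in $\Z^d/Q^N\Z^d$. Since $T$ is a local biholomorphism, $\tau^N(p)$ has no repeated factors. Up to a unit, it is therefore a product of $c_N$ polynomials $p(\zeta z)$, and so $Q^N\mc N$ is a translate of $c_N\mc N$.

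It follows that $Q$ preserves the real span $\Gamma_\R$ of $\Gamma$, which has some dimension $s\geqslant1$. Let $b>1$ be the modulus of the determinant of $Q$ on $\Gamma_\R$. Comparing volumes gives $b^N=c_N^s$. On the other hand, $\Gamma'=\Gamma_\R\cap\Z^d$ satisfies $\Gamma'\cap Q^N\Z^d=Q^N\Gamma'$, so $c_N\geqslant b^N/[\Gamma':\Gamma]$ for all $N$. Hence $s=1$.

By irreducibility, $p$ is a unit times $z^\gamma-a$, where $\gamma$ generates $\Gamma'$ and $a\ne0$. Finally, $Q\gamma=\pm b\gamma$ and $p\mid\tau(p)$ give $a^{\pm b}=a$, so $|a|=1$.
\end{proof}

The spaces $V(x)$ in the next proof are analogues of the dark subspaces of quantum trajectories \cite{MK}. Step~2 parallels the fact that algebraic Mahler functions are rational \cite{Nishioka}.

\begin{prop}\label{prop:rigid}
Suppose that a normalised family admits a non-zero fixed measure $W\dd x$. Then there is a matrix $\Pi\ne0$ of trigonometric polynomials with $\Pi=\Pi^*=\Pi^2=\Theta\Pi$. Moreover, $P(x)$ maps $\ran\Pi(Tx)$ isometrically onto $\ran\Pi(x)$ for every $x$.
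\end{prop}

\begin{proof}
\emph{Step 1: an invariant projection.} We may assume that $\tr W=1$. The column spaces of the $P_N$ over $\K$ decrease, so they are constant from some $N_0$ on. Put $E(x)=\ran P_{N_0}(x)$. For almost every $y$, the matrix $P(y)$ maps $E(Ty)$ bijectively onto $E(y)$.

Let $\mc S(x)$ be the real vector space of Hermitian matrices $Y$ with $\ran Y\subseteq E(x)$ that satisfy Eq.~\eqref{eq:flat}. Let
\[
\Delta(x)=\{Y\in\mc S(x)\mid Y\geqslant0,\ \tr Y=1\}.
\]
This set is compact and convex, and it contains $W(x)$ for almost every $x$. Let $V(x)$ be the span of the ranges of its elements, and let $\Pi(x)$ be the orthogonal projection onto $V(x)$. The ring of Laurent polynomials is Noetherian, so finitely many of the equations $\tr(C_{N,k}(x)Y)=0$ imply all the others. By the Tarski--Seidenberg theorem, all these objects are therefore semialgebraic in the coordinates $t_i=\tan\pi x_i$. In particular, they are measurable.

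For almost every $y$, the map $Y\mapsto P(y)YP(y)^*$ sends $\mc S(Ty)$ injectively into $\mc S(y)$ and preserves traces. Since $T$ preserves Haar measure, the inequality $\dim\mc S(Ty)\leqslant\dim\mc S(y)$ is an equality almost everywhere, and the map is onto. As $P(y)$ is injective on $E(Ty)$, the image of $Y$ is positive semidefinite exactly when $Y$ is. So $\Delta(Ty)$ is mapped onto $\Delta(y)$, and $P(y)V(Ty)=V(y)$. By ergodicity, $r=\dim V(x)\geqslant1$ is almost everywhere constant.

By convexity, some element of $\Delta(x)$ has range $V(x)$. Hence
\[
\delta(x):=\max_{Y\in\Delta(x)}\det\big(Y|_{V(x)}\big)^{1/r}\in(0,1].
\]
Let $H(y)$ be the compression of $P(y)^*P(y)$ to $V(Ty)$. The inequality of arithmetic and geometric means gives
\[
\delta(y)=\big(\det H(y)\big)^{1/r}\,\delta(Ty)\leqslant r^{-1}\tr H(y)\,\delta(Ty).
\]
The normalisation says that $\mc L(P^*P)=\bbo$, so averaging over $y\in T^{-1}x$ yields $\mc L\delta\leqslant\delta$. Both sides have the same integral. Thus equality holds almost everywhere, and $H(y)$ is a scalar. The scalar is $1$, since traces are preserved on $\Delta(Ty)$. So $P(y)$ maps $V(Ty)$ isometrically onto $V(y)$, and $\Theta\Pi=\Pi$ almost everywhere.

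\emph{Step 2: $\Pi$ is rational.} A semialgebraic function is real-analytic and algebraic on some open ball \cite[Chs.~2 and 8]{BCR}. So, on some ball in $\R^d$, the entries of $\Pi$ are analytic and algebraic over $\C(t_1,\dots,t_d)=\K$. Since $P$ is injective on the column space of $\tau(P_{N_0})$ over $\K$, it has a left inverse $R\in\Mat(n,\K)$ on that space. Then
\begin{equation}\label{eq:forward}
\Pi(Ty)=R(y)\,\Pi(y)\,R(y)^*\qquad\text{for almost every }y .
\end{equation}

Call an open convex set $U\subset\C^d$ that meets $\R^d$ \emph{good} if some meromorphic function on $U$ agrees with $\Pi$ almost everywhere on $U\cap\R^d$. That function is then unique. Some ball with real centre is good. If $U$ is good, then so are its integer translates, and so is $Q^{\mathsf T}U$ by Eq.~\eqref{eq:forward}. As $Q$ is expanding, every ball around the origin is good. Hence $\Pi$ extends to a $\Z^d$-periodic meromorphic function on $\C^d$, that is, to a meromorphic function of $z\in(\C^\times)^d$.

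Each entry $f$ of this extension satisfies an equation $a_\ell f^\ell+\dots+a_0=0$ with $a_i\in\C[z]$ and $a_\ell\ne0$. Then $a_\ell f$ is a root of a monic polynomial over $\C[z]$, so it is bounded by $C(1+\|z\|)^C$ for some $C$. It is therefore holomorphic on $(\C^\times)^d$, and a polynomial by Cauchy's estimates. From now on, $\Pi$ denotes the resulting element of $\Mat(n,\K)$.

\emph{Step 3: $\Pi$ is polynomial.} Let $g$ be the least common denominator of the entries of $\Pi$ in the ring of Laurent polynomials. From $\Pi=P\tau(\Pi)P^*$, we get $g\mid\tau(g)$. If $g$ is not a unit, it has a factor $z^\gamma-a$ as in Lemma~\ref{lem:divisor}. Since $\|g\Pi\|\leqslant|g|$ on $\T^d$, the polynomial matrix $g\Pi$ vanishes on $\{x\in\T^d\mid z^\gamma=a\}$. Choosing a basis of $\Z^d$ that contains $\gamma$, we see that $z^\gamma-a$ divides $g\Pi$. This contradicts the minimality of $g$. So $\Pi$ is a trigonometric polynomial, and the claimed properties hold everywhere by continuity.
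\end{proof}

\begin{theorem}\label{thm:lebesgue}
For a primitive substitution on a finite alphabet, the following are equivalent:
\begin{enumerate}
\item the spectrum is not singular;
\item for some non-zero $u\colon\A\to\C$, one has $\widehat\Sigma_u(m)=0$ for all but finitely many $m$.
\end{enumerate}
In the constant-length case, they are also equivalent to:
\begin{enumerate}
\setcounter{enumi}{2}
\item there are a non-zero $u\colon\A\to\C$ and $C>0$ such that, for all $w\in X$ and $\ell\geqslant1$,
\[
\sup_{x\in\T}\Big|\sum_{0\leqslant m<\ell}u(w_m)\,\ee^{2\pi\ii mx}\Big|\leqslant C\sqrt\ell .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Every letter has positive frequency, so $u\ne0$ implies $\Sigma_u\ne0$. Under (ii), the measure $\Sigma_u$ has a polynomial density. Under (iii), its Fej\'er means are bounded by $C^2$. So each of these conditions implies (i).

Assume (i). Define $F_0\colon\A\to\C^\A$ by $F_0(a)=e_a$, and matrices $B_j$ by $B_je_a=e_{\sub_j(a)}$. By unique ergodicity $\mu_N=\mu$, so $\Sigma_{F_0}$ is fixed for the family $(B_j)$. By Lemma~\ref{lem:reduction}, its absolutely continuous part has total mass $M\ne0$, and $q^{-1}\sum_jB_jMB_j^*=M$.

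We pass to a normalised quotient, by choosing an extreme point of the spectral hull of \cite{Queffelec,Bartlett}. Let $\Psi(h)=q^{-1}\sum_jB_j^*hB_j$, and let $\mc H$ be the cone of matrices $h\geqslant0$ with $\Psi(h)=h$. The Ces\`aro limit $h_0$ of the bounded sequence $\Psi^N(\bbo)$ lies in $\mc H$, and $\tr(h_0M)=\tr M>0$. So some $h$ on an extreme ray of $\mc H$ has $\tr(hM)>0$. Write $h=J^*J$ with $J\colon\C^\A\to\C^n$ surjective. Since $\sum_j|JB_jv|^2=q|Jv|^2$, the equations $JB_j=A_jJ$ define a normalised family $(A_j)$ with bounded products. The map $F=JF_0$ satisfies $F\circ\sub_j=A_jF$. The measure $\Sigma_F=J\Sigma_{F_0}J^*$ is fixed for $(A_j)$, and it is not singular because $\tr(JMJ^*)>0$.

If $Y$ is Hermitian and $\sum_jA_j^*YA_j=qY$, then $J^*(\bbo\pm\epsilon Y)J\in\mc H$ for small $\epsilon$. By extremality, $Y$ is scalar. So the adjoint of $\Phi$, and hence $\Phi$ itself, has a one-dimensional space of fixed points. By Lemma~\ref{lem:riesz}(iii), all fixed measures are proportional. Proposition~\ref{prop:rigid} now gives
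\begin{equation}\label{eq:projection}
\Sigma_F=c\,\Pi\dd x\qquad\text{for some }c>0 .
\end{equation}
Any non-zero component $u$ of $F$ therefore satisfies (ii).

We show that $u$ also satisfies (iii) in constant length $L$. Write $\bbo-\Pi=\sum_iG_iz^i$. By Eq.~\eqref{eq:projection}, the continuous function $\sum_iG_iF(w_{-i})$ has $L^2$-norm zero, so it vanishes on the minimal subshift $X$. Put
\[
S_N(w,x)=\sum_{0\leqslant m<L^N}F\big((\sub^Nw)_m\big)z^m,\qquad s_N=\sup_{w,x}|S_N(w,x)| .
\]
All coefficients of $(\bbo-\Pi)S_N$ vanish, except for boundedly many near $m=0$ and $m=L^N$. So this vector is uniformly bounded. Now $S_{N+1}(w,x)=\sqrt L\,P(x)S_N(w,Tx)$, and $P(x)$ is isometric on $\ran\Pi(Tx)$. Hence $s_{N+1}\leqslant\sqrt L\,s_N+O(1)$, and $s_N=O(L^{N/2})$. A legal word of length $\ell$ splits into at most $2L$ supertiles of each level $N$ with $0\leqslant N\leqslant\log_L\ell$. Summing over these gives (iii).
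\end{proof}

\begin{coro}\label{coro:corner}
Suppose that a primitive substitution on a finite alphabet does not have singular spectrum. Then:
\begin{enumerate}
\item it has a Lebesgue component of multiplicity at least two;
\item its substitution matrix has at least two eigenvalues of modulus $\sqrt q$, counted with multiplicity;
\item for all large $N$, no column $\sub_k^{(N)}$ at a vertex $k$ of the convex hull of $D_N$ is bijective.
\end{enumerate}
In particular, a primitive constant-length substitution on a finite alphabet whose first or last column is bijective has singular spectrum. The same holds for a block substitution with one bijective corner column.
\end{coro}

\begin{proof}
We keep the notation of the previous proof, and let $r$ be the rank of $\Pi$. The exterior power $\wedge^r\Pi$ is a projection of rank one. It equals $ff^*/(f^*f)$ for a vector $f=\sum f_mz^m$ of Laurent polynomials without a common factor. The entries of $ff^*$ have no common factor either, and $\wedge^r\Pi$ is polynomial, so $f^*f$ is a unit. Being non-negative on $\T^d$, it is constant, and we may take $|f|=1$. By Proposition~\ref{prop:rigid},
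\begin{equation}\label{eq:plucker}
(\wedge^rP_N)\,\tau^N(f)=\varphi_Nf,
\end{equation}
where $\varphi_N=f^*(\wedge^rP_N)\tau^N(f)$ is a trigonometric polynomial of modulus one, and hence a monomial. So the non-zero coefficients on the right of Eq.~\eqref{eq:plucker} are bounded away from zero, uniformly in $N$.

If $r=1$, each coefficient on the left is a single product $q^{-N/2}A_kf_m$, which tends to zero uniformly. Hence $r\geqslant2$. By Eq.~\eqref{eq:projection}, the components of $F$ generate a subspace with Lebesgue spectrum of multiplicity $r$, which proves (i). The matrix $\sqrt q\,P(0)$ is a quotient of the substitution matrix $\sum_jB_j$, and $P(0)$ acts unitarily on $\ran\Pi(0)$. This proves (ii).

For (iii), let $k$ be a vertex at which $\sub^{(N)}_k$ is bijective. Then $B_k^{(N)}$ is invertible, and so is its quotient $A^{(N)}_k$. Choose $\xi$ with rationally independent coordinates such that $k$ minimises $\xi\cdot k$ on $D_N$. The leading coefficient on the left of Eq.~\eqref{eq:plucker} is then $q^{-Nr/2}(\wedge^rA_k^{(N)})f_m\ne0$ for some $m$. It is $O(q^{-Nr/2})$, so $N$ is bounded.

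Finally, if $j$ is a corner of a block $D$, then $(\sub_j)^N$ is the column at a corner of $D_N$.
\end{proof}

\subsection{A bijective substitution with Lebesgue diffraction}
Let $\A=\F_2^\Z\times\F_2$, and let $\alpha$ be the left shift on $\F_2^\Z$. Choose $b\in\F_2^\Z$ such that every binary word occurs in $b_0b_1b_2\cdots$. Define a substitution of length two by
\begin{equation}\label{eq:example}
\sub_j(\omega,s)=(\alpha\omega+jb,\ s+j\omega_0),\qquad j\in\{0,1\}.
\end{equation}
Both columns are homeomorphisms of the Cantor set $\A$.

\begin{theorem}\label{thm:example}
The bijective substitution in Eq.~\eqref{eq:example} is primitive, and its subshift is strictly ergodic. For the weight $u(\omega,s)=(-1)^s$, the diffraction is Lebesgue measure.
\end{theorem}

\begin{proof}
For $k=\sum_{i<N}k_i2^i$, induction gives
\begin{equation}\label{eq:letters}
\sub_k^{(N)}(\omega,s)=\Big(\alpha^N\omega+\sum_lk_l\,\alpha^lb,\ \ s+\sum_ik_i\,\omega_{N-1-i}+\sum_{i<l}b_{l-i-1}k_ik_l\Big).
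\end{equation}
The choice of $b$ has the following consequence.
\begin{itemize}
\item[$(*)$] If $(\delta_i)\in\F_2^\Z$ is non-zero and finitely supported, then $\sum_i\delta_ib_{l+i}=1$ for infinitely many $l>0$.
\end{itemize}

Let $\chi$ be a non-trivial character of the group $\A$, and consider the average $2^{-N}\sum_k\chi(\sub_k^{(N)}(a))$. If $\chi$ does not involve $s$, the summand is $(-1)$ raised to an affine function of the digits $k_l$. By $(*)$, this function is non-constant for large $N$, and the average is zero. Otherwise, the exponent is quadratic, and its alternating form has off-diagonal entries $b_{|l-i|-1}$. By $(*)$, for each $t$, the first $t$ rows of this matrix are linearly independent once $N$ is large. So its rank $r_N$ tends to infinity, and the standard bound for quadratic Gauss sums shows that the average is at most $2^{-r_N/2}$ in modulus.

It follows that $2^{-N}\sum_kf\circ\sub_k^{(N)}$ converges uniformly to the Haar integral of $f$, for every $f\in C(\A)$. Taking $f\geqslant0$ supported in a given open set shows that $\sub$ is primitive. Primitivity implies minimality, and together with this uniform convergence it implies unique ergodicity \cite{MRW:compact}; see also \cite[Sec.~2.1]{MRW}.

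Now fix $m\ne0$ and $t\geqslant1$. Fix the lowest $t$ digits of $k$ so that adding $m$ does not affect the higher ones, and let $(\delta_i)_{i<t}\ne0$ record which digits change. By Eq.~\eqref{eq:letters}, the product $u(\sub^{(N)}_{k+m}(a))\,u(\sub_k^{(N)}(a))$ depends on the higher digits only through the factor $(-1)^\lambda$, where
\[
\lambda=\sum_{t\leqslant l<N}k_l\sum_{i<t}\delta_i\,b_{l-i-1}.
\]
By $(*)$, this linear form is non-zero for large $N$. The sum over the higher digits then vanishes, for every $a\in\A$. The excluded choices of low digits have proportion $\varepsilon_t(m)$, so Eq.~\eqref{eq:desub} gives $|\widehat\Sigma_u(m)|\leqslant\varepsilon_t(m)$. Letting $t\to\infty$, we obtain $\widehat\Sigma_u(m)=0$ for all $m\ne0$, while $\widehat\Sigma_u(0)=1$.
\end{proof}

Thus the compactness of $\mc G$ cannot be omitted from Theorem~\ref{thm:singular}. We do not know whether the position of the column matters in Corollary~\ref{coro:corner}.

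\begin{question}
Can a primitive constant-length substitution on a finite alphabet have both a bijective interior column and a Lebesgue component?
\end{question}

\end{document}
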